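\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\title{Extremal function for $(k+1)$-connected subgraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove a conjecture of Mader from 1979: for $n\ge k^2+k$, every $n$-vertex graph with more than
$\tfrac{3k-1}{2}(n-k)$ edges has a $(k+1)$-connected subgraph. In particular, average degree $3k-1$ forces such a subgraph.
Both bounds are tight, and a quadratic lower bound on $n$ is necessary in the first one.
\end{abstract}

\section{Introduction}

A classical theorem of Mader~\cite{mader72} says that every graph of average degree at least $4k$ has a
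$(k+1)$-connected\footnote{Graphs are finite and simple, and $k$ is a positive integer. A graph is \emph{$(k+1)$-connected}
if it has at least $k+2$ vertices and stays connected whenever at most $k$ of them are deleted.} subgraph.
This is the standard way of passing from density to connectivity, and many arguments about minors,
subdivisions and linkages begin with it.

The constant $4$ is not optimal, but it cannot be lowered below $3$. Let $n$ be a multiple of $k$, take an independent set $I$ of size $k$
and $n/k-1$ disjoint cliques of size $k$, and join $I$ completely to all the cliques. A $(k+1)$-connected subgraph would have to lie in the union
of $I$ with a single clique. There the vertices of $I$ have degree $k$, and only $k$ other vertices remain, so no such subgraph exists.
The graph has
\begin{equation}\label{eq-mader}
\frac{3k-1}{2}\,(n-k)
\end{equation}
edges. In 1979, Mader~\cite{mader79} conjectured that when $n$ is large in terms of $k$, no $n$-vertex graph without
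a $(k+1)$-connected subgraph has more edges than this.

Mader verified his conjecture for $k\le 6$, and for general $k$ and large $n$ he proved an upper bound of the form $ck(n-k)$ with $c=1+1/\sqrt{2}$.
Matula~\cite{matula} lowered the leading coefficient to $5/3$. Yuster~\cite{yuster} obtained $c=193/120$ for $n\ge 9k/4$,
and Bernshteyn and Kostochka~\cite{bk} obtained $c=19/12$ for $n\ge 5k/2$.

A related line of work asks for the subgraph to be large. Carmesin~\cite{carmesin} showed that average degree $10k/3$ forces
a $(k+1)$-connected subgraph with more than $2k$ vertices, and that the constant $10/3$ is sharp for this variant.
We also recall a recent result of Liu and Ning, by which average degree $3.109k$ forces such a subgraph with about $1.2k$ vertices.
These are the strongest bounds known to us. All of them have a larger leading coefficient than Mader's conjecture predicts.
Our main result is that the conjecture holds exactly.

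\begin{theorem}\label{thm-main}
Let $G$ be a graph with $n\ge k^2+k$ vertices. If $G$ has more than $\tfrac{3k-1}{2}(n-k)$ edges, then it has a $(k+1)$-connected subgraph.
\end{theorem}

The assumption on $n$ has the right order of magnitude: for infinitely many $k$, the statement fails when $n=k^2/4+k$
(Observation~\ref{obs-tight}). No such assumption is needed for the version with average degree, and
the proof also controls the size of the subgraph.

\begin{theorem}\label{thm-avg}
Let $r$ be an integer with $1\le r\le k$. Every non-null graph of average degree at least $3k-1+r(r-1)/k$ has
a $(k+1)$-connected subgraph with more than $k+r$ vertices. In particular, average degree at least $3k-1$ forces a $(k+1)$-connected subgraph.
\end{theorem}

By the example above, $3k-1$ cannot be replaced by any smaller real number.

Our strategy comes from Dvo\v{r}\'ak's determination of the extremal function for rooted $K_5$ minors~\cite{dvorak}, which in turn builds on
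the work of Thomas and Wollan~\cite{tw,wollan}. He measures the density of a graph relative to a set of roots. To carry an induction across a small separation,
he then proves a whole scale of statements that trade this density against edges among the roots.
We use none of his theorems, but we follow the same plan with a continuous scale. The proof is self-contained.

\subsection{AI usage declaration}

The proofs in this paper were found and written by an AI system.

\section{Generalization and proof ideas}

For the rest of the paper, we fix integers $k$ and $r$ with $1\le r\le k$, and we put
$$t=\frac12\Bigl(3k-1+\frac{r(r-1)}{k}\Bigr).$$
A graph is \emph{brittle} if it has no $(k+1)$-connected subgraph with more than $k+r$ vertices.
For Theorem~\ref{thm-main} only the case $r=1$ is needed, and then the brittle graphs are those with no $(k+1)$-connected subgraph at all.

We use the notation of~\cite{dvorak}. A \emph{$k$-rooted graph} is a graph $G$ together with a set $X_G$ of $k$ of its vertices, called \emph{roots}.
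We write $n(G)$ for the number of non-root vertices and $\rho(G)$ for the number of edges that have a non-root end.
The \emph{$t$-density} of $G$ is $\rho_t(G)=\rho(G)-t\cdot n(G)$.

Like the earlier work on the conjecture, we repeatedly cut the graph along $k$ vertices.
A \emph{split} of a graph $G$ is a pair $(G_1,G_2)$ of induced subgraphs with $G_1\cup G_2=G$ that have exactly $k$ common vertices
and more than $k$ vertices each. We always regard $G_1$ and $G_2$ as $k$-rooted graphs whose roots are their common vertices.
If $G$ has roots of its own, they play no role in this definition.

\begin{observation}\label{obs-split}
Every brittle graph $G$ with more than $k+r$ vertices has a split $(G_1,G_2)$. Both parts are brittle, and $n(G_1)+n(G_2)=|V(G)|-k$.
\end{observation}
\begin{proof}
The graph $G$ has at least $k+2$ vertices and is not $(k+1)$-connected, so some two vertices $a$ and $b$ are separated by a set of at most $k$ other vertices.
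Enlarge this set to a set $S$ of size $k$ avoiding $a$ and $b$. Let $G_1$ be induced by $S$ and the component of $G-S$ containing $a$,
and let $G_2$ be induced by $S$ and the other components.
\end{proof}

Suppose that we try to prove the bound $t(|V(G)|-k)$ by induction. The parts of a split may be too small to satisfy it.
On the other hand, the edges inside the separator are counted in both parts, so a part may exceed the bound
provided that its roots span enough edges. This suggests the following rooted statement.

\begin{theorem}\label{thm-rooted}
Every brittle $k$-rooted graph $G$ satisfies
$$\rho_t(G)+\min\Bigl(1,\frac{r\cdot n(G)}{k^2}\Bigr)\cdot|E(G[X_G])|\le 0.$$
\end{theorem}

Theorem~\ref{thm-rooted} is still not strong enough for an induction. A split of $G$ need not respect $X_G$, so each part
receives some of the old roots in addition to $k$ new ones. After several steps, a part contains overlapping remnants of many separators,
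and it is charged only a fraction of each edge inside them. We record all these discounts by assigning vectors to the vertices.

A \emph{labelling} of a graph $G$ is a map $u$ from $V(G)$ to some Euclidean space $\RR^d$ such that each vector $u(a)$ has
non-negative coordinates and norm at most one. For $a,b\in V(G)$, let
$$y_u(a,b)=\sqrt{1-\langle u(a),u(b)\rangle}.$$
Let $P(G)$ be the set of ordered pairs $(a,b)$ of vertices that are equal or adjacent; thus $|P(G)|=2|E(G)|+|V(G)|$.
For a $k$-rooted graph $G$ and a real number $\lambda\in(0,1]$, we define the \emph{weight} and the \emph{resultant} of $u$ by
\begin{align*}
W_\lambda(G,u)&=\lambda\sum_{(a,b)\in P(G)\cap X_G^2} y_u(a,b)+\sum_{(a,b)\in P(G)\setminus X_G^2} y_u(a,b),\\
c_\lambda(G,u)&=\lambda\sum_{a\in X_G}u(a)+\sum_{a\in V(G)\setminus X_G}u(a).
\end{align*}
The weight is a discounted count of edges, and the norm of the resultant measures the total discount.

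Let $s$ be a real number. We say that $s$ is \emph{admissible} for a $k$-rooted graph $G$ with $n(G)\ge 1$ if
$$r\le s\le \min\bigl(k,\,k^2/n(G)\bigr).$$
For such $s$, the graph $G$ is \emph{$s$-bounded} if every labelling $u$ of $G$ satisfies
\begin{equation}\label{eq-bounded}
W_\lambda(G,u)+\sqrt{s^2-r^2}\cdot\|c_\lambda(G,u)\|\le \Bigl(3k+\frac{s^2}{k}\Bigr)n(G),
\quad\text{where }\lambda=\frac{s\cdot n(G)}{k^2}.
\end{equation}
This is the statement that we prove by induction.

\begin{theorem}\label{thm-mainplus}
Every brittle $k$-rooted graph $G$ with $n(G)\ge 1$ is $s$-bounded for every admissible $s$.
\end{theorem}

When $n(G)>k$, we split the graph and share the separator between the two parts in proportion to their sizes.
Weights and resultants then add up, and the triangle inequality gives the induction step.
When $n(G)\le k$, we instead descend through successive splits at random, and compare the outcome with the labelling.
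Before giving the details, let us derive the other theorems.

\begin{proof}[Proof of Theorem~\ref{thm-rooted}]
We use induction on $x=n(G)$, the case $x=0$ being trivial. Suppose first that $1\le x\le k^2/r$.
Apply Theorem~\ref{thm-mainplus} with $s=r$ and with the zero labelling. Writing $\lambda=rx/k^2$, we get
$$2\rho(G)+x+\lambda\bigl(2|E(G[X_G])|+k\bigr)\le \Bigl(3k+\frac{r^2}{k}\Bigr)x.$$
Since $\lambda k=rx/k$, this says that $\rho(G)+\lambda|E(G[X_G])|\le tx$, as required.

Suppose now that $x>k^2/r$, so that the claim reads $|E(G)|\le tx$. Since $x>r$, the graph has a split $(G_1,G_2)$.
Let $S$ be the common root set of its parts, and let $\lambda_i=\min(1,r\cdot n(G_i)/k^2)$ for $i\in\{1,2\}$. We have $\lambda_1+\lambda_2\ge 1$, and so
the induction hypothesis gives
\[
|E(G)|\le\sum_{i=1}^2\bigl(\rho(G_i)+\lambda_i|E(G[S])|\bigr)\le t\cdot n(G_1)+t\cdot n(G_2)=tx.\qedhere
\]
\end{proof}

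\begin{proof}[Proof of Theorems~\ref{thm-main} and~\ref{thm-avg}]
Let $G$ be a brittle graph with $n\ge k$ vertices, and choose any $k$ of them as roots.
If $r=1$ and $n\ge k^2+k$, then Theorem~\ref{thm-rooted} gives $|E(G)|\le t(n-k)$, which proves Theorem~\ref{thm-main}.
For arbitrary $r$ and $n\ge k$, it gives $|E(G)|\le t(n-k)+\binom{k}{2}<tn$, so $G$ has average degree less than $2t$.
So does every non-null graph with fewer than $k$ vertices, and Theorem~\ref{thm-avg} follows.
\end{proof}

Theorem~\ref{thm-mainplus} also bounds the amount by which smaller graphs can exceed (\ref{eq-mader}).
Taking $r=1$, $s=k^2/x$ and the zero labelling, we obtain the following.

\begin{corollary}\label{cor-middle}
Let $k\le x\le k^2$. A graph with $k+x$ vertices and no $(k+1)$-connected subgraph has at most
$\tfrac{3k-1}{2}x+\tfrac{k}{2}\bigl(\tfrac{k^2}{x}-1\bigr)$ edges.
\end{corollary}

An error term of order $k^3/x$ does occur. The first half of the next construction is the repeated halving that goes back to Matula~\cite{matula}.

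\begin{observation}\label{obs-tight}
Let $k=2^m$ with $m\ge 2$, and let $0\le j\le m-2$. There is a graph with $k+2^jk$ vertices and no $(k+1)$-connected subgraph
whose number of edges exceeds \emph{(\ref{eq-mader})} by
$$h_j=\frac{(k-2^j)(k-2^{j+1})}{6\cdot 2^j}>0.$$
In particular, Theorem~\ref{thm-main} does not extend to $n=k^2/4+k$.
\end{observation}
\begin{proof}
To \emph{double} a graph along a set $S$ of $k$ vertices, take two copies of it and identify the two copies of each vertex of $S$.
This creates no $(k+1)$-connected subgraph, because such a subgraph would lie in one copy.

Let $H_0=K_{k+1}$. For $i=1,\ldots,m$, obtain $H_i$ by doubling $H_{i-1}$ along a set of size $k$ containing $T_1\cup\dots\cup T_{i-1}$,
and let $T_i$ consist of the $2^i$ vertices of $H_i$ outside this set. This is possible since $2+4+\dots+2^{i-1}\le k$.
Each $T_i$ induces two disjoint cliques of size $2^{i-1}$ with no edges between them, and $H_m$ has no other non-edges.
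Thus $G_0=H_m$ has $2k$ vertices and $\binom{2k}{2}-\frac{k^2-1}{3}$ edges, which exceeds (\ref{eq-mader}) by $h_0$.

Obtain $G_{j+1}$ by doubling $G_j$ along the union $S_j$ of its $2^j$ copies of $T_{m-j}$. These copies are disjoint and pairwise non-adjacent,
so $S_j$ induces $2^{j+1}$ disjoint cliques of size $k/2^{j+1}$. If $G_j$ exceeds (\ref{eq-mader}) by $h_j$, then $G_{j+1}$ exceeds it by
$2h_j-\frac k2\bigl(\frac{k}{2^{j+1}}-1\bigr)=h_{j+1}$.
\end{proof}

\section{Preliminaries}

A discount on the roots can be moved into the labelling, at the price of one more coordinate.

\begin{lemma}\label{lemma-lift}
Let $u$ be a labelling of a $k$-rooted graph $G$, and let $0<\lambda\le\lambda'\le 1$. Then $G$ has a labelling $u'$ such that
$$W_{\lambda'}(G,u')\ge W_\lambda(G,u)\quad\text{and}\quad
\|c_{\lambda'}(G,u')\|^2=\|c_\lambda(G,u)\|^2+k^2(\lambda'^2-\lambda^2).$$
\end{lemma}
\begin{proof}
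Let $\tau=\lambda/\lambda'$. Put $u'(a)=\bigl(\tau u(a),\sqrt{1-\tau^2}\bigr)$ if $a$ is a root, and $u'(a)=(u(a),0)$ otherwise.
These vectors have non-negative coordinates and norm at most one.

If $a$ and $b$ are both roots (possibly equal), then
$$1-\langle u'(a),u'(b)\rangle=\tau^2\bigl(1-\langle u(a),u(b)\rangle\bigr),$$
and so $\lambda' y_{u'}(a,b)=\lambda y_u(a,b)$. For every other pair, the inner product is multiplied by $\tau$ or by $1$.
As it is non-negative, we get $y_{u'}(a,b)\ge y_u(a,b)$. This proves the first claim.
The second one holds because $c_{\lambda'}(G,u')=\bigl(c_\lambda(G,u),\,k\sqrt{\lambda'^2-\lambda^2}\bigr)$.
\end{proof}

Consequently, it is enough to prove Theorem~\ref{thm-mainplus} for the largest admissible number.

\begin{corollary}\label{cor-mono}
Let $s\le s'$ be admissible for a $k$-rooted graph $G$. If $G$ is $s'$-bounded, then it is $s$-bounded.
\end{corollary}
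\begin{proof}
Let $x=n(G)$, $\lambda=sx/k^2$ and $\lambda'=s'x/k^2$. Given a labelling $u$, let $u'$ be as in Lemma~\ref{lemma-lift},
and write $c=c_\lambda(G,u)$ and $c'=c_{\lambda'}(G,u')$. Then $\|c'\|^2=\|c\|^2+(x/k)^2(s'^2-s^2)$.
Applying the Cauchy--Schwarz inequality to the vectors
$\bigl(\sqrt{s^2-r^2},\sqrt{s'^2-s^2}\bigr)$ and $\bigl(\|c\|,\tfrac xk\sqrt{s'^2-s^2}\bigr)$, we get
$$\sqrt{s^2-r^2}\cdot\|c\|+\frac xk(s'^2-s^2)\le\sqrt{s'^2-r^2}\cdot\|c'\|.$$
Since $G$ is $s'$-bounded, it follows that
\begin{align*}
W_\lambda(G,u)+\sqrt{s^2-r^2}\cdot\|c\|&\le W_{\lambda'}(G,u')+\sqrt{s'^2-r^2}\cdot\|c'\|-\frac xk(s'^2-s^2)\\
&\le\Bigl(3k+\frac{s^2}{k}\Bigr)x.\qedhere
\end{align*}
\end{proof}

\section{Random descent}

In this section the graphs have no roots. We give each vertex a mass, split the graph, and move all the mass lying outside the separator to one randomly chosen side.
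We then continue on that side. The lemma below describes the factor by which the mass of each vertex has been multiplied at the end.
For a function $\omega$ on the vertices and a set $Z$, we write $\omega(Z)=\sum_{a\in Z}\omega(a)$.

\begin{lemma}\label{lemma-descent}
Let $G$ be a brittle graph with vertex set $V$ of size $k+x$, where $x\ge 1$, and let $\omega:V\to(0,\infty)$.
There is a random function $f:V\to[0,\infty)$, defined on a finite probability space, with the following properties.
Let $K(a,b)=\EE[f(a)f(b)]$.
\begin{itemize}
\item[(i)] $\EE[f(a)]=1$ for every $a\in V$.
\item[(ii)] $\sum_{a\in V}\omega(a)f(a)=\omega(V)$ in every outcome.
\item[(iii)] $K(a,b)\ge 1$ for every $(a,b)\in P(G)$.
\item[(iv)] Let $g(a,b)=1-1/K(a,b)$ for $(a,b)\in P(G)$, and $g(a,b)=1$ for all other pairs in $V^2$. Then
$$\sum_{(a,b)\in V^2}g(a,b)\ge x^2-r^2.$$
\end{itemize}
\end{lemma}
\begin{proof}
Note that (iii) makes $g$ non-negative. We use induction on $x$. If $x\le r$, then the constant function $f=1$ has all four properties.

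Suppose that $x>r$, and let $(G_1,G_2)$ be a split of $G$. Let $S$ be the set of common vertices of the two parts. For $i\in\{1,2\}$, let
$$A_i=V(G_i)\setminus S,\qquad x_i=|A_i|,\qquad \theta_i=\frac{\omega(A_i)}{\omega(A_1)+\omega(A_2)}.$$
Let $\omega_i$ be equal to $\omega$ on $S$ and to $\omega/\theta_i$ on $A_i$, so that $\omega_i(V(G_i))=\omega(V)$.
Let $f_i$, $K_i$ and $g_i$ be given by the induction hypothesis for $G_i$ and $\omega_i$.
To generate $f$, choose $i\in\{1,2\}$ with probability $\theta_i$, sample $f_i$, and put
$$f(a)=\begin{cases}
f_i(a)&\text{if $a\in S$,}\\
f_i(a)/\theta_i&\text{if $a\in A_i$,}\\
0&\text{if $a\in A_{3-i}$.}
\end{cases}$$
Property (i) is immediate. Property (ii) holds since
$$\sum_{a\in V}\omega(a)f(a)=\sum_{a\in V(G_i)}\omega_i(a)f_i(a)=\omega_i(V(G_i))=\omega(V).$$
The function $K$ is symmetric, and
$$K(a,b)=\begin{cases}
\theta_1K_1(a,b)+\theta_2K_2(a,b)&\text{if $a,b\in S$,}\\
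K_i(a,b)&\text{if $a\in A_i$ and $b\in S$,}\\
K_i(a,b)/\theta_i&\text{if $a,b\in A_i$.}
\end{cases}$$
As there are no edges between $A_1$ and $A_2$, this gives (iii).

For (iv), we compare $g$ with $g_1$ and $g_2$ pair by pair. Recall that $G_1$ and $G_2$ are induced subgraphs of $G$.
Each of the following relations is trivial for pairs outside $P(G)$, where all the functions involved are equal to $1$.
\begin{itemize}
\item If $a,b\in S$, then $g(a,b)\ge\theta_1g_1(a,b)+\theta_2g_2(a,b)$, because the function $z\mapsto 1-1/z$ is concave for $z>0$.
\item If one of $a$ and $b$ is in $A_i$ and the other one is in $S$, then $g(a,b)=g_i(a,b)\ge\theta_ig_i(a,b)$.
\item If $a,b\in A_i$, then $g(a,b)=(1-\theta_i)+\theta_ig_i(a,b)$.
\item If one of $a$ and $b$ is in $A_1$ and the other one is in $A_2$, then $g(a,b)=1$.
\end{itemize}
Summing over all ordered pairs, we obtain
\[
\sum_{(a,b)\in V^2}g(a,b)\ge\sum_{i=1}^2\bigl(\theta_i(x_i^2-r^2)+(1-\theta_i)x_i^2\bigr)+2x_1x_2=x^2-r^2.\qedhere
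\]
\end{proof}

\section{The case of at most $k$ non-root vertices}

We can now prove the base case of Theorem~\ref{thm-mainplus}.

\begin{lemma}\label{lemma-small}
Every brittle $k$-rooted graph $G$ with $1\le n(G)\le k$ is $k$-bounded.
\end{lemma}
\begin{proof}
Let $V=V(G)$, $x=n(G)$ and $\lambda=x/k\le 1$. Fix a labelling $u$, and write $y=y_u$, $W=W_\lambda(G,u)$ and $c=c_\lambda(G,u)$.
We need to show that
\begin{equation}\label{eq-goal}
W+\sqrt{k^2-r^2}\cdot\|c\|\le 4kx.
\end{equation}
Let $\omega(a)=\lambda$ for the roots and $\omega(a)=1$ for the other vertices. Then $\omega(V)=2x$ and $c=\sum_{a\in V}\omega(a)u(a)$.
Let $f$, $K$ and $g$ be given by Lemma~\ref{lemma-descent} for this choice of $\omega$.

For $(a,b)\in V^2$, define $\gamma(a,b)$ and $\alpha(a,b)$ by the following table.
\begin{center}
\begin{tabular}{l|ccc}
&$\gamma(a,b)$&$\alpha(a,b)$&$\omega(a)\omega(b)/\lambda$\\
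\hline
both $a$ and $b$ are roots&$\lambda$&$\lambda$&$\lambda$\\
exactly one is a root&$1$&$1$&$1$\\
neither is a root&$1$&$\lambda$&$1/\lambda$
\end{tabular}
\end{center}
We have $W=\sum_{(a,b)\in P(G)}\gamma(a,b)y(a,b)$. In each row of the table, the square of the first entry is the product of the other two.
Hence, the inequality between the arithmetic and the geometric mean gives
\begin{equation}\label{eq-amgm}
2W\le\sum_{(a,b)\in P(G)}\frac{\alpha(a,b)}{K(a,b)}+\frac1\lambda\sum_{(a,b)\in P(G)}K(a,b)\,\omega(a)\omega(b)\,y(a,b)^2.
\end{equation}

Since $\alpha\ge\lambda$ and $g\ge 0$, Lemma~\ref{lemma-descent}(iv) bounds the first sum as follows:
\begin{align*}
\sum_{(a,b)\in P(G)}\frac{\alpha(a,b)}{K(a,b)}&=\sum_{(a,b)\in V^2}\alpha(a,b)\bigl(1-g(a,b)\bigr)\\
&\le(\lambda k^2+2kx+\lambda x^2)-\lambda(x^2-r^2)=3kx+\lambda r^2.
\end{align*}
The summand of the second sum is non-negative on all of $V^2$, so we may extend the summation to $V^2$.
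By parts (i) and (ii) of Lemma~\ref{lemma-descent} and the convexity of the squared norm,
\begin{align*}
&\sum_{(a,b)\in V^2}K(a,b)\,\omega(a)\omega(b)\bigl(1-\langle u(a),u(b)\rangle\bigr)\\
&\qquad=\EE\biggl[\Bigl(\sum_{a\in V}\omega(a)f(a)\Bigr)^2\biggr]-\EE\biggl[\Bigl\|\sum_{a\in V}\omega(a)f(a)u(a)\Bigr\|^2\biggr]
\le 4x^2-\|c\|^2.
\end{align*}
As $4x^2/\lambda=4kx$, substituting both bounds into (\ref{eq-amgm}) gives
$$2W+\frac{\|c\|^2}{\lambda}\le 7kx+\lambda r^2.$$
Finally,
$$2\sqrt{k^2-r^2}\cdot\|c\|\le\frac{\|c\|^2}{\lambda}+\lambda(k^2-r^2)=\frac{\|c\|^2}{\lambda}+kx-\lambda r^2.$$
Adding the last two inequalities and dividing by two, we get (\ref{eq-goal}).
\end{proof}

\section{Larger graphs}

It remains to carry out the induction step.

\begin{proof}[Proof of Theorem~\ref{thm-mainplus}]
We use induction on $x=n(G)$. If $x\le k$, then the claim follows from Lemma~\ref{lemma-small} and Corollary~\ref{cor-mono}.
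If $x>k^2/r$, then no number is admissible and there is nothing to prove. Hence, suppose that $k<x\le k^2/r$.
By Corollary~\ref{cor-mono}, it suffices to show that $G$ is $s$-bounded for $s=k^2/x$. For this value of $s$, we have $\lambda=1$ in (\ref{eq-bounded}).

Since $x>k\ge r$, Observation~\ref{obs-split} gives a split $(G_1,G_2)$ of $G$. For $i\in\{1,2\}$, let $x_i=n(G_i)$.
We have $1\le x_i<x$, so $s$ is admissible for $G_i$, and $G_i$ is $s$-bounded by the induction hypothesis.
The corresponding parameter in (\ref{eq-bounded}) is $\lambda_i=sx_i/k^2=x_i/x$, and thus $\lambda_1+\lambda_2=1$.

Let $u$ be a labelling of $G$, and let $u_i$ be its restriction to $V(G_i)$. A pair of $P(G)$ with both entries in $V(G_1)\cap V(G_2)$
is counted in the weights of the two parts with coefficients $\lambda_1$ and $\lambda_2$. Every other pair of $P(G)$ is counted in exactly one of them, with coefficient $1$.
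The same holds for the vertices in the resultants. Therefore,
\begin{align*}
W_1(G,u)&=W_{\lambda_1}(G_1,u_1)+W_{\lambda_2}(G_2,u_2),\\
c_1(G,u)&=c_{\lambda_1}(G_1,u_1)+c_{\lambda_2}(G_2,u_2).
\end{align*}
By the triangle inequality,
\begin{align*}
W_1(G,u)+\sqrt{s^2-r^2}\cdot\|c_1(G,u)\|
&\le\sum_{i=1}^2\Bigl(W_{\lambda_i}(G_i,u_i)+\sqrt{s^2-r^2}\cdot\|c_{\lambda_i}(G_i,u_i)\|\Bigr)\\
&\le\Bigl(3k+\frac{s^2}{k}\Bigr)(x_1+x_2)=\Bigl(3k+\frac{s^2}{k}\Bigr)x.
\end{align*}
So $G$ is $s$-bounded, and the proof is complete.
\end{proof}

\end{document}
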